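\documentclass{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{conjecture}[proposition]{Conjecture}
\newtheorem{corollary}[proposition]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{ex}[proposition]{Example}
\newtheorem{conv}[proposition]{Convention}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Val}{\mathcal{V}}
\newcommand{\bsep}{\beta_{\mathrm{sep}}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\lm}{lm}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Logarithmic degree bounds for separating invariants of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In characteristic zero the orbits of a finite group $G$ in any representation are separated by polynomial invariants of degree $O(\exp(G)\log|G|)$. The origin is the only common zero of the homogeneous invariants of positive degree at most $\exp(G)(1+\log(|G|/\exp(G)))$; this expression is the classical bound of van Emde Boas and Kruyswijk for the Davenport constant. The separating Noether number of every finite group is determined up to a bounded power: it is polynomially equivalent to the largest element order multiplied by $\log|G|$. For $p$-groups the same is proved for the ordinary Noether number.

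\noindent 2020 MSC: 13A50 (Primary) 11B75, 14F18, 20C15 (Secondary)

\noindent Keywords: separating invariants, Noether number, Davenport constant, log canonical threshold
\end{abstract}

\section{Introduction}

The \emph{Davenport constant} $\mathsf{D}(G)$ of a finite abelian group $G$ is the largest length of a minimal zero-sum sequence over $G$. Although its value is unknown in general, its size is understood up to a logarithmic factor. Van Emde Boas and Kruyswijk \cite{ebk} proved in 1969 that
\begin{equation}\label{eq:ebk}
\exp(G)\le \mathsf{D}(G)\le \exp(G)\Bigl(1+\log\frac{|G|}{\exp(G)}\Bigr),
\end{equation}
where $\exp(G)$ is the exponent of $G$ and $\log$ is the natural logarithm.

For an arbitrary finite group, invariant theory provides three related quantities
\[\sigma(G)\le\bsep(G)\le\beta(G).\]
They are the least degrees up to which one must take polynomial invariants in order, respectively, to cut out the origin, to separate the orbits, and to generate all invariants, in every complex representation of $G$. The \emph{Noether number} $\beta(G)$ equals $\mathsf{D}(G)$ when $G$ is abelian, by B. Schmid \cite{schmid}. The \emph{separating Noether number} $\bsep(G)$ was introduced by Kohls and Kraft \cite{kohls-kraft}. The number $\sigma(G)$ was studied by Cziszter and Domokos \cite{cd}, who identified it with the growth rate $\lim_k\beta_k(G)/k$ of the generalized Noether numbers, as part of their program of extending results on the Davenport constant to non-abelian groups.

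The general upper bounds in the literature are far from \eqref{eq:ebk}. Noether's bound is $\beta(G)\le|G|$. By \cite{cd}, a non-cyclic group satisfies $\sigma(G)\le|G|/p$ with $p$ the least prime factor of $|G|$, and the groups with $\beta(G)\ge|G|/2$ are listed in \cite{cd:large}. Heged\H us, Mar\'oti and Pyber \cite{hmp} saved a power of $|G|$ for large classes of groups; for instance $\beta(G)\le|G|^{39/40}$ for simple groups of Lie type. Precise information on $\bsep(G)$ concerns mainly abelian groups \cite{domokos,huang}, groups close to cyclic ones, and groups of small order \cite{domokos-schefler}.

Our main result, Theorem~\ref{thm:main}, shows that for $\sigma(G)$ and $\bsep(G)$ the order of $G$ always enters logarithmically. For every finite group,
\[\sigma(G)\le \exp(G)\Bigl(1+\log\frac{|G|}{\exp(G)}\Bigr),\qquad
\bsep(G)\le 2\exp(G)\Bigl(1+\log\frac{|G|^2}{\exp(G)}\Bigr).\]
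The exponent of a non-abelian group can be much larger than the maximal order $o(G)$ of its elements, so we prove a bound in terms of $o(G)$ as well. Combined with an easy lower bound (Proposition~\ref{prop:lower}) it reads
\[\max\{o(G),(\log|G|)^{1/4}\}\le\bsep(G)\le 16\,o(G)^2\log^2(3|G|).\]
Thus $\bsep(G)$ is polynomially equivalent to $o(G)\log|G|$, uniformly over all non-trivial finite groups. The upper bounds use no structure theory of finite groups.

These results come from Theorem~\ref{thm:interpolation}, which bounds the degree needed to interpolate an arbitrary function on an orbit. Its proof adapts the method of the recent proof of Fujita's freeness conjecture \cite{fujita}. From there we take the idea of minimizing an exponential sum of vanishing orders, the use of flag varieties to obtain a minimizer, and the exclusion of a positive dimensional centre by a variation along it and the Brunn--Minkowski inequality. (The passage from a general point of the centre to a special one goes back to Angehrn and Siu \cite{angehrn-siu}.) No result of \cite{fujita} is assumed. Bounds of Fujita type grow with the dimension, which for the regular representation is $|G|$. The new point is to sum over all degrees, with a weight that is optimized as well; then the dimension cancels and only $\log|G|$ remains. The element orders enter through a lower bound for the degrees of cones with many symmetries, which is proved in Section~\ref{sec:cones}.

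In Section~\ref{sec:pgroups} a short $p$-adic argument gives $\beta(G)\le\exp(G)(\log_p|G|)^3$ for every non-trivial $p$-group. We do not obtain a bound of this type on $\beta(G)$ for all groups, and leave it as Conjecture~\ref{conj}.

\section{Preliminaries}\label{sec:prel}

All $G$-modules are finite dimensional over $\C$. (The upper bounds carry over to any field of characteristic zero by a change of scalars.) For a graded algebra $R$ we denote by $R_{\le j}$ the sum of its homogeneous components of degree at most $j$. For a $G$-module $V$, the numbers $\sigma(G,V)$, $\bsep(G,V)$ and $\beta(G,V)$ are the least $d$ such that the homogeneous invariants of degree $1,\dots,d$ have no common zero besides $0$, separate the orbits, and generate $\C[V]^G$, respectively. Their suprema over all $V$ are $\sigma(G)$, $\bsep(G)$ and $\beta(G)$.

The \emph{interpolation degree} $\iota(G,V)$ is the least $d$ such that every function on every $G$-orbit in $V$ is the restriction of a polynomial of degree at most $d$. Products of affine linear functions show that $\iota(G,V)\le|G|-1$.

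\begin{conv}
Up to and including Theorem~\ref{thm:interpolation}, $G$ is a finite subgroup of $GL(V)$, and we write
\[N:=|G|,\qquad m:=\dim V\ge1,\qquad S:=\C[V],\qquad R:=S^G.\]
\end{conv}

By a \emph{valuation} we mean a quasi-monomial valuation centred on $V$, see \cite{jm}. It is given by a birational morphism $\mu:Y\to V$ with $Y$ smooth, by local coordinates $y_1,\dots,y_m$ at a point of $Y$ in which the Jacobian of $\mu$ is a unit times $\prod y_i^{a_i}$, and by real weights $\alpha_1,\dots,\alpha_m\ge0$. The value $v(f)$ is the least weight of a monomial in the Taylor series of $f\circ\mu$. The \emph{log discrepancy} of $v$ is
\[A(v):=\sum_i\alpha_i(a_i+1).\]
The coordinates of positive weight define an irreducible subvariety $T$ through the chosen point, and the closure of $\mu(T)$ is the \emph{centre} of $v$. Neither $v$ nor $A(v)$ changes if the chosen point is moved to a general point of $T$ and the coordinates of weight zero are replaced by others. We write $\Val_x$ for the set of valuations whose centre contains $x\in V$. It includes the trivial valuation, whose centre is $V$, and the order of vanishing $\ord_x$, for which $A(\ord_x)=m$.

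For a non-zero ideal $\mathfrak a\subseteq S$ put $v(\mathfrak a):=\min_{f\in\mathfrak a}v(f)$. We shall use the following standard facts.

\begin{enumerate}[(V1)]
\item Fix non-zero $f_1,\dots,f_M\in S$ and a log resolution of the divisor of their product. For every valuation $v$ there is a valuation $\bar v$, given by weights on the components of the normal crossing divisor of this resolution, such that $\bar v(f_i)=v(f_i)$ for all $i$, $A(\bar v)\le A(v)$, and the centre of $\bar v$ contains that of $v$ \cite[Sections 4 and 5]{jm}.

\item The \emph{log canonical threshold} $\lct_x(\mathfrak a)$ is the minimum of $A(v)/v(\mathfrak a)$ over the $v\in\Val_x$ with $v(\mathfrak a)>0$; it is $\infty$ if there is no such $v$. For non-constant $f$ one has $\lct_x(f)\ge1/\deg f$. Hence $v(f)\le A(v)\deg f$ for all $f\ne0$ \cite[Sections 9.3 and 9.5]{lazarsfeld}.

\item For an algebraic family of non-zero ideals $\mathfrak a_u$ and a real number $c$, the set $\{(x,u):\lct_x(\mathfrak a_u)\le c\}$ is Zariski closed \cite[Theorem 3.1]{demailly-kollar}, \cite[Section 9.5.D]{lazarsfeld}.

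\item If $0<c<\lct_x(\langle f_1,\dots,f_M\rangle)$, then there are $c_i\ge0$ with $\sum c_i=c$ such that $\sum c_iv(f_i)\le A(v)$ for all $v\in\Val_x$. Indeed, by the summation formula \cite{takagi,jow-miller} the multiplier ideal of $\langle f_1,\dots,f_M\rangle^c$ is the sum of those of the products $\prod f_i^{c_i}$, so one summand is trivial at $x$.

\item Let $\mathfrak b\ne0$ be generated by polynomials of degree at most $a$, let $c>0$ be rational, and let $d\ge0$ be an integer with $d+m+1>ca$. Then every function on the set of isolated points of $\{z\in V:\lct_z(\mathfrak b)\le c\}$ is the restriction of a polynomial of degree at most $d$. This follows from Nadel's vanishing theorem $H^1(\mathbb P^m,\mathcal O(d)\otimes\mathcal J(\mathfrak b^c))=0$, applied to the homogenized generators \cite[Section 9.4]{lazarsfeld}.
\end{enumerate}

\section{Lower bound for the degree of a cone}\label{sec:cones}

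A \emph{cone} is an irreducible closed subvariety $C\subseteq V$ of positive dimension that is stable under scalars. Denote by $G_C$ the group of automorphisms of $C$ induced by the elements of $G$ that preserve $C$. We call a real number $B\ge1$ \emph{admissible} if
\[|G_C|\le B^{\dim C}\deg C\qquad\text{for every cone }C.\]
Let $\pi:\mathbb P^m\to\mathbb P^m/G$ be the quotient map of the projective completion of $V$. A general fibre of its restriction to the closure $\bar C$ is a free $G_C$-orbit, so $\bar C\to\pi(\bar C)$ has degree $|G_C|$.

\begin{lemma}\label{lemma:exp}
The number $\exp(G)$ is admissible.
\end{lemma}

\begin{proof}
The stabilizer of any point of $\mathbb P^m$ acts trivially on the fibre of $\mathcal O(\exp(G))$. By Kempf's descent lemma \cite[Theorem 2.3]{drezet} this bundle is $\pi^*\mathcal L$ for a line bundle $\mathcal L$. If $\dim C=k$, then the positive number $\exp(G)^k\deg C/|G_C|$ is the intersection number $(\mathcal L^k\cdot\pi(\bar C))$, which is an integer.
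\end{proof}

To replace the exponent by the element orders we use a metric argument. Fix a $G$-invariant Hermitian norm on $V$. Write $\mathbb S(U)$ for the unit sphere of a Euclidean space $U$, and $\mathbb T$ for the circle group, which acts on $V$ by scalars.

\begin{lemma}\label{lemma:sphere}
Let $U$ be a finite dimensional real orthogonal representation of $\mathbb T$ with $U^{\mathbb T}=0$. Suppose that $\Psi:\mathbb S(V)\to\mathbb S(U)$ is smooth, $G$-invariant and $\mathbb T$-equivariant, and that $\|d\Psi\|\le\Lambda$. Then $|G_C|\le\Lambda^{2k-1}\deg C$ for every cone $C$ of dimension $k$.
\end{lemma}

\begin{proof}
We refer to \cite{simon} for currents and varifolds. On either sphere the action of $\mathbb T$ is generated by a nowhere vanishing vector field $\xi$. A differential form is \emph{horizontal} if its contraction with $\xi$ is zero. A \emph{connection} is an invariant $1$-form $\vartheta$ with $\vartheta(\xi)=1$, for example $\langle\xi,\cdot\rangle/|\xi|^2$. Call an integral $(2k-1)$-cycle $X$ \emph{fibred} if it is $\mathbb T$-invariant and annihilates the horizontal forms, and in this case set
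\[\chi(X):=X\bigl(\vartheta\wedge(d\vartheta)^{k-1}\bigr).\]
This does not depend on the connection. Indeed, passing from $\vartheta$ to $\vartheta'$ changes the form by an exact form and by the horizontal form $(\vartheta'-\vartheta)\wedge\sum_i(d\vartheta)^i\wedge(d\vartheta')^{k-1-i}$. Consequently smooth equivariant maps send fibred cycles to fibred cycles and preserve $\chi$.

Let $\omega$ be the volume of the unit sphere of dimension $2k-1$. We claim that a fibred cycle in $\mathbb S(U)$ with $\chi\ne0$ has mass at least $\omega$. The conditions of being fibred and of having a given value of $\chi$ are weakly closed. By the Federer--Fleming compactness theorem there is a cycle $X_0\ne0$ of least mass satisfying them. The flow of an invariant vector field is equivariant, so the first variation of the mass of $X_0$ vanishes on invariant vector fields. Since $X_0$ is invariant, averaging over $\mathbb T$ shows that it vanishes on all vector fields tangent to $\mathbb S(U)$. Hence the real cone over $X_0$ is a stationary integral varifold in $U$. Its density is at least $1$ at each point of its support \cite[\S17]{simon}, and at the origin the density is the mass of $X_0$ divided by $\omega$. The claim follows.

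The link $\Sigma:=C\cap\mathbb S(V)$ is a fibred cycle of mass $\omega\deg C$. By Stokes' formula $\chi(\Sigma)$ is a non-zero multiple of the volume of the part of $C$ in the unit ball. The group $G_C$ acts on $\Sigma$ by orientation preserving isometries, freely outside a null set. Therefore $\Psi_*\Sigma=|G_C|X$, where $X$ is the push-forward of the restriction of $\Sigma$ to a Borel fundamental domain. Thus $X$ is a fibred integral cycle with $\chi(X)\ne0$, and its mass is at most $\Lambda^{2k-1}\omega\deg C/|G_C|$. Now apply the claim.
\end{proof}

\begin{proposition}\label{prop:order}
Let $n\ge2$, and suppose that every eigenvalue of every element of $G$ has order at most $n$. Then $n^2\log(3N)$ is admissible.
\end{proposition}

\begin{proof}
Put $\Lambda^2:=n^2\log(3N)$. It suffices to construct a map $\Psi$ as in Lemma~\ref{lemma:sphere}. Let $\phi$ be the probability density on $V$ proportional to $e^{-\Lambda^2|y|^2/2}$, and for $x\in V$ set
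\[\psi_x(y):=\Bigl(\frac1N\sum_{g\in G}\phi(y-gx)\Bigr)^{1/2}.\]
Then $\psi:x\mapsto\psi_x$ is a smooth, $G$-invariant and $\mathbb T$-equivariant map to the unit sphere of the real Hilbert space $L^2(V)$. If $\partial$ is the derivative with respect to $x$ in a unit direction, the Cauchy--Schwarz inequality gives
\[\|\partial\psi_x\|^2\le\frac1{4N}\sum_{g\in G}\int\frac{(\partial\phi(y-gx))^2}{\phi(y-gx)}\,dy=\frac{\Lambda^2}4.\]

Let $\zeta:=e^{i\pi/n}$. Every eigenvalue of every element of $G$ has distance at least $2\sin(\pi/2n)\ge\sqrt8/n$ from $\zeta$. Hence $|gx-\zeta hx|^2\ge8/n^2$ for all $g,h\in G$ and $x\in\mathbb S(V)$. Since $\int\sqrt{\phi(y-a)\phi(y-b)}\,dy=e^{-\Lambda^2|a-b|^2/8}$, we obtain
\[\langle\psi_x,\psi_{\zeta x}\rangle\le Ne^{-\Lambda^2/n^2}=\frac13.\]
So $\|\psi_x-\psi_{\zeta x}\|^2\ge4/3$, and the component of $\psi_x$ orthogonal to the $\mathbb T$-fixed vectors has norm at least $1/\sqrt3$. By compactness of $\mathbb S(V)$ there is a finite dimensional $\mathbb T$-stable subspace $U\subset L^2(V)$ with $U^{\mathbb T}=0$ whose orthogonal projection $P$ satisfies $\|P\psi_x\|\ge1/2$ for all $x\in\mathbb S(V)$. Take $\Psi(x):=P\psi_x/\|P\psi_x\|$.
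\end{proof}

Admissibility will be used through Hilbert functions. For a closed subvariety $Z\subseteq V$ let $h_Z(j)$ be the dimension of the space of restrictions of $R_{\le j}$ to $Z$. Since $R[x_0]$ is finitely generated, we can fix $l\ge1$ such that $R_{\le lj}=(R_{\le l})^j$ for all $j\ge1$. In particular $R_{\le l}$ generates $R$.

\begin{lemma}\label{lemma:hilbert}
Let $B$ be admissible and $B'>B$. There is an integer $L>ml$ such that
\[k!\,h_Z(L-ml)\ge(L/B')^k\]
for every irreducible closed subvariety $Z\subseteq V$ of any dimension $k\ge1$.
\end{lemma}

\begin{proof}
The top degree forms of the polynomials vanishing on $Z$ define a variety of dimension $k$. Let $C$ be one of its $k$-dimensional components. Top degree forms of invariants are invariants, whence $h_Z\ge h_C$.

Embed $\mathbb P^m/G$ in a projective space by means of $R_{\le l}$. Then $j\mapsto h_C(lj)$ is the Hilbert function of $\pi(\bar C)$. The degree of this variety is $l^k\deg C/|G_C|$, so it is at least $D:=\lceil(l/B)^k\rceil$. Note that $D\le l^m$. Projecting birationally onto a hypersurface in $\mathbb P^{k+1}$ we get for $j\ge l^m$ that
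\[h_C(lj)\ge\sum_{i=0}^{D-1}\binom{j-i+k}{k}\ge\frac{(l/B)^k(j-l^m)^k}{k!}.\]
Take $L:=l(j+m)$ with $j$ so large that $(j-l^m)/B\ge(j+m)/B'$.
\end{proof}

\section{Some basic properties of valuations}\label{sec:valuations}

Three lemmas are needed for the minimization in Section~\ref{sec:interpolation}. The convexity in the first one is a form of an inequality of Xu and Zhuang \cite{xu-zhuang}, the second follows \cite{fujita}, and the third refines a degeneration argument of de Fernex, Ein and Musta\c t\u a \cite{dfem}.

\begin{lemma}\label{lemma:convex}
Fix $x\in V$ and non-zero $f_1,\dots,f_M\in S$. Let $\mathcal C$ be the set of $(\lambda,c)\in\mathbb R_{\ge0}^M\times\mathbb R_{\ge0}$ for which some $v\in\Val_x$ satisfies $A(v)\le c$ and $v(f_i)\ge\lambda_i$ for all $i$. Then $\mathcal C$ is a closed convex cone.
\end{lemma}

\begin{proof}
By (V1) we only need weights on the divisors through finitely many strata of a single resolution. For each stratum, $A(v)$ and the $v(f_i)$ are linear in the weights, the weights with $A(v)\le c$ form a compact set, and making a weight zero can only enlarge the centre. So $\mathcal C$ is closed. It is clearly stable under positive scalars.

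For a rational vector $\lambda\ne0$ choose a positive integer $D$ such that $D/\lambda_i$ is an integer whenever $\lambda_i>0$, and put $\mathfrak a:=\langle f_i^{D/\lambda_i}:\lambda_i>0\rangle$. By (V2),
\begin{equation}\label{eq:lct}
(\lambda,c)\in\mathcal C\quad\Longleftrightarrow\quad D\lct_x(\mathfrak a)\le c.
\end{equation}
Suppose that $v,w\in\Val_x$ and $\lambda_i\le v(f_i)+w(f_i)$ for all $i$. Apply (V4) to the generators of $\mathfrak a$ and to any $c'<\lct_x(\mathfrak a)$. Adding the resulting inequalities for $v$ and $w$ gives $Dc'\le A(v)+A(w)$. Hence $(\lambda,A(v)+A(w))\in\mathcal C$ by \eqref{eq:lct}. As $\mathcal C$ is closed, it follows that $\mathcal C+\mathcal C\subseteq\mathcal C$.
\end{proof}

A basis of a finite dimensional space is \emph{adapted} to a chain of subspaces if it contains a basis of each member. Any two chains have a common adapted basis. A valuation $v$ defines in a finite dimensional subspace $E\subset S$ the chain $\{f\in E:v(f)\ge s\}$, $s\in\mathbb R$. Let $\lambda(v,E)$ be the non-decreasing list of the values of $v$ on a basis adapted to this chain. It dominates, entry by entry, the corresponding list for any other basis of $E$.

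Fix an integer $J\ge0$. The \emph{profile} of $v$ is
\[\lambda(v):=\bigl(\lambda(v,R_{\le0}),\dots,\lambda(v,R_{\le J})\bigr).\]
Let $\lambda$ be a tuple of non-negative non-decreasing lists of the same lengths, and let $c\ge0$. Define $X(\lambda,c)$ as the set of $x\in V$ for which some $v\in\Val_x$ satisfies $A(v)\le c$ and $\lambda(v)\ge\lambda$.

\begin{lemma}\label{lemma:closed}
Each $X(\lambda,c)$ is Zariski closed. For fixed $x$, the set of pairs $(\lambda,c)$ with $x\in X(\lambda,c)$ is closed in the Euclidean topology.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the product over $j\le J$ of the varieties of complete flags $R_{\le j}=F_{j,1}\supset F_{j,2}\supset\cdots$. Let $K(\lambda,c)\subseteq V\times\mathcal F$ consist of the $(x,F)$ for which some $v\in\Val_x$ satisfies $A(v)\le c$ and $v\ge\lambda_{j,i}$ on $F_{j,i}$ for all $j,i$. These inequalities can be tested on adapted bases, which can be chosen algebraically, locally on $\mathcal F$. So for rational $\lambda$ the set $K(\lambda,c)$ is Zariski closed by \eqref{eq:lct} and (V3). In general it is the intersection of the $K(\lambda',c)$ with rational $\lambda'\le\lambda$, by Lemma~\ref{lemma:convex}. Its image $X(\lambda,c)$ in $V$ is closed because $\mathcal F$ is projective.

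Suppose that $(\lambda,c)$ is a limit of pairs $(\lambda',c')$ with $x\in X(\lambda',c')$. For $0<\varepsilon<1$ the fibres of $K((1-\varepsilon)\lambda,c+\varepsilon)$ over $x$ are non-empty, closed and nested, so they have a common point $F$. Then $(x,F)\in K(\lambda,c)$ by Lemma~\ref{lemma:convex}.
\end{proof}

Fix linear coordinates $x_1,\dots,x_m$ on $V$ and a monomial order, and write $\lm(f)\in\mathbb N^m$ for the exponent of the leading monomial of $f$.

\begin{lemma}\label{lemma:leading}
Suppose that the centre $Z$ of $v$ has positive dimension. There is a vector $c\in\mathbb R^m_{\ge0}$ with at least one zero entry such that $\sum c_i\le A(v)$ and $v(f)\le\langle c,\lm(f)\rangle$ for all non-zero $f\in S$.
\end{lemma}

\begin{proof}
The initial ideal of $I(Z)$ has infinite codimension, so it contains no power of some variable, say $x_1$. Its zero set then contains $z_0:=(1,0,\dots,0)$. For $a\in\mathbb R^m$ put $p(a):=A(v)\max\{0,a_2,\dots,a_m\}$. We first show that $v(f)\le p(a)$ when $a=\lm(f)$.

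We may assume that $v(f)>0$. Choose positive integer weights $w_1,\dots,w_m$ that select the leading monomials of $f$ and of a Gr\"obner basis of $I(Z)$. The polynomials
\[f_s:=s^{\langle w,a\rangle}f(s^{-w_1}x_1,\dots,s^{-w_m}x_m)\]
form an algebraic family over $\C$, with $f_0$ a non-zero multiple of $x^a$. For $s\ne0$ the threshold of $f_s$ is at most $A(v)/v(f)$ at every point of $\mathrm{diag}(s^{w_i})Z$. The limit of these varieties at $s=0$ is the zero set of the initial ideal \cite[Theorem 15.17]{eisenbud}. By (V3) we get $\lct_{z_0}(x^a)\le A(v)/v(f)$. As $\lct_{z_0}(x^a)=1/\max\{0,a_2,\dots,a_m\}$, this is the desired inequality.

The pairs $(\lm(f),v(f))$ form a semigroup. Hence the convex cone they generate is disjoint from the open convex cone $\{(a,y):y>p(a)\}$. A separating hyperplane yields $c\in\mathbb R^m$ with $v(f)\le\langle c,\lm(f)\rangle$ for all $f$, and $\langle c,a\rangle\le p(a)$ for all $a\in\mathbb R^m$. The latter condition forces $c_1=0$, $c_i\ge0$ and $\sum c_i\le A(v)$.
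\end{proof}

\section{The interpolation degree of an orbit}\label{sec:interpolation}

Fix $x\in V$ and an admissible number $B\le N$, and put $\rho:=B(1+\log(N/B))$. We are going to construct an invariant divisor of degree about $m-1+\rho$ that is log canonical at $x$ and has $\{x\}$ as a log canonical centre. The summand $m$ will then be absorbed in (V5).

Choose a real number $r$ with $\rho<r<\lfloor\rho\rfloor+1$, and set
\[t:=m-1+r,\qquad\varphi(\tau):=r\tau-1-\log(N\tau).\]
The function $\varphi$ is increasing for $\tau\ge1/r$. Moreover $1/r<1/B$ and $\varphi(1/B)>0$. So we can fix $\tau_0$, $\tau_1$ and $B'$ with
\[\frac1r<\tau_1<\frac1{B'}<\frac1B,\qquad 0<\tau_0<\tau_1,\qquad t\tau_0<\varphi(\tau_1).\]
Let $L$ be given by Lemma~\ref{lemma:hilbert}. Next take a large number $q$; the requirements on it will depend only on $G$, $V$ and the constants fixed so far. Finally take $J\ge L$ so large that
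\begin{equation}\label{eq:tail}
\sum_{j>J-L}e^{-\tau_0j/q}\dim R_{\le j}\le\frac1q.
\end{equation}

For a valuation $v$ and a finite dimensional $E\subset S$ with $\lambda(v,E)=(\lambda_i)$, put
\[Q(v,E):=\sum_ie^{-\lambda_i/q}=\frac1q\int_0^\infty\dim\bigl(E/\{f\in E:v(f)>s\}\bigr)\,e^{-s/q}\,ds.\]
The integral shows that $Q(v,E)$ increases with $E$ and that $Q(v,E+E')\le Q(v,E)+Q(v,E')$. Clearly $Q(v,fE)=e^{-v(f)/q}Q(v,E)$. For $\tau\ge\tau_0$ write $\theta:=e^{-\tau/q}$ and define
\begin{align*}
Q(v,\tau)&:=(1-\theta)\sum_{j\ge0}\theta^j\,Q(v,R_{\le\min\{j,J\}}),\\
\Phi(v,\tau)&:=A(v)+t\tau+\log Q(v,\tau)-m\log q-m.
\end{align*}
If $s_1,\dots,s_M$ is a basis of $R_{\le J}$ adapted to the degree, that is, to the chain of the $R_{\le j}$, then
\begin{equation}\label{eq:basis}
1\le Q(v,\tau)\le\sum_ie^{-(v(s_i)+\tau\deg s_i)/q},
\end{equation}
with equality on the right when the basis is adapted to $v$ too. Note that $\Phi$ is a continuous function of $A(v)$, $\lambda(v)$ and $\tau$, increasing in $A(v)$ and decreasing in $\lambda(v)$.

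\begin{lemma}\label{lemma:min}
The function $\Phi$ attains its minimum $\Phi_0$ on $\Val_x\times[\tau_0,\infty)$, and $\Phi_0\le t\tau_0+m/q$.
\end{lemma}

\begin{proof}
Since $Q\ge1$, both $A(v)$ and $\tau$ are bounded along a minimizing sequence. So is $\lambda(v)$, by (V2). Pass to a subsequence on which all three converge, and apply Lemma~\ref{lemma:closed}. For the upper bound evaluate $\Phi$ at $(\ord_x,\tau_0)$, using
\[Q(\ord_x,E)\le\sum_{a\in\mathbb N^m}e^{-|a|/q}\le(q+1)^m.\]
Here and below $|a|$ is the sum of the entries of $a$.
\end{proof}

From now on $(v,\tau)$ is a minimizer, and $Z\ni x$ is the centre of $v$. From $Q\ge1$, $t\ge1$ and Lemma~\ref{lemma:min} we get $A(v)+\tau=O(\log q)$, with a constant independent of $J$. Given a basis $s_1,\dots,s_M$ of $R_{\le J}$ adapted to both the degree and $v$, we write
\[p_i:=\frac{e^{-(v(s_i)+\tau\deg s_i)/q}}{Q(v,\tau)},\qquad\text{so that }\sum_ip_i=1.\]

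\begin{lemma}\label{lemma:tau}
If $q$ is large enough and $\dim Z>0$, then $\tau<\tau_1$.
\end{lemma}

\begin{proof}
Take $c$ from Lemma~\ref{lemma:leading}. The space $S_{\le j}$ has a basis adapted to $v$ whose members have distinct leading monomials. Hence $Q(v,S_{\le j})\ge\sum_{|a|\le j}e^{-\langle c,a\rangle/q}$, and
\begin{equation}\label{eq:S}
(1-\theta)\sum_{j\ge0}\theta^jQ(v,S_{\le j})\ge\prod_{i=1}^m\frac q{c_i+\tau}\ge\frac{q^m}{\tau}\,e^{-A(v)-(m-1)(\tau-1)}.
\end{equation}
In the last step one factor has $c_i=0$, and $y\le e^{y-1}$ is applied to the others.

The graded $R$-module $S$ is finitely generated of rank $N$. So there are non-zero homogeneous $b_1,\dots,b_N\in S$ and $\Delta\in R$, independent of $q$, with $\Delta S\subseteq\sum b_iR$. Put $\delta:=\deg\Delta$. Then $\Delta S_{\le j}\subseteq\sum b_iR_{\le j+\delta}$, and by (V2)
\[Q(v,S_{\le j})\le Ne^{\delta A(v)/q}Q(v,R_{\le j+\delta}).\]
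Together with \eqref{eq:tail} this bounds the left hand side of \eqref{eq:S} from above by
\[Ne^{\delta(A(v)+\tau)/q}\bigl(Q(v,\tau)+1/q\bigr)\le Ne^{(\delta(A(v)+\tau)+1)/q}\,Q(v,\tau).\]
Taking logarithms we find $\Phi_0\ge\varphi(\tau)-O(q^{-1}\log q)$. If $\tau\ge\tau_1$, then $\varphi(\tau)\ge\varphi(\tau_1)>t\tau_0$, which contradicts Lemma~\ref{lemma:min} for large $q$.
\end{proof}

\begin{proposition}\label{prop:point}
If $q$ is large enough, then $Z=\{x\}$.
\end{proposition}

\begin{proof}
Suppose that $k:=\dim Z>0$, so that $\tau<\tau_1$. We shall decrease $\Phi$ by a valuation centred at a general point of $Z$, and then specialize this point to $x$.

Let $v$ be given on $\mu:Y\to V$ by positive weights $\alpha=(\alpha_1,\dots,\alpha_a)$ on coordinates $y_1,\dots,y_a$ defining $T$ (possibly $a=0$). Take a general point $\tilde z\in T$. Then $z:=\mu(\tilde z)$ is a smooth point of $Z$, and $T\to Z$ is smooth at $\tilde z$. Since $Z\to V/G$ is finite and $R_{\le l}$ generates $R$, the differentials of the elements of $R_{\le l}$ span the cotangent space of $Z$ at $z$. Choose affine linear functions $u_1,\dots,u_k$ on $V$ that vanish at $z$ and restrict to local coordinates on $Z$. Complete the $y_i$ and the $u_i\circ\mu$ to a coordinate system at $\tilde z$.

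Write the exponents of monomials in these three groups of coordinates as $(\kappa,\gamma,\eta)$. Order them first by $\langle\alpha,\kappa\rangle$, then by $|\gamma|$, and then lexicographically. This is a monomial order. Let $\nu(f)$ be the least exponent in the Taylor series of $f\circ\mu$, and put $\Gamma_j:=\nu(R_{\le j}\setminus\{0\})$. Then $|\Gamma_j|=\dim R_{\le j}$ and $\Gamma_i+\Gamma_j\subseteq\Gamma_{i+j}$. Choose a basis $(s_i)$ of $R_{\le J}$ that is adapted to the degree and has distinct values $\nu(s_i)=(\kappa_i,\gamma_i,\eta_i)$. It is adapted to $v$, and $v(s_i)=\langle\alpha,\kappa_i\rangle$. We claim that
\begin{equation}\label{eq:moment}
\sum_ip_i|\gamma_i|>kq.
\end{equation}

If $f$ does not vanish on $Z$, then $\nu(f)=(0,\gamma,0)$, where $\gamma$ is the least exponent in the expansion of $f|_Z$ in $u_1,\dots,u_k$. Hence $\Gamma'_j:=\{\gamma:(0,\gamma,0)\in\Gamma_j\}$ has $h_Z(j)$ elements. By the choice of $z$, the set $\Gamma'_l$ contains $0$ and the standard basis vectors, so $\{0,1\}^k\subseteq\Gamma'_{ml}$.

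Fix $(\kappa,\eta)$ for the moment, and put
\[M_j:=\{\gamma:(\kappa,\gamma,\eta)\in\Gamma_{\min\{j,J\}}\},\qquad d_j:=(k!\,|M_j|)^{1/k}.\]
For $j\le J-L$ we have $M_{j+L}\supseteq M_j+\Gamma'_{L-ml}+\{0,1\}^k$, and therefore
\[M_{j+L}+[0,1]^k\supseteq\bigl(M_j+[0,1]^k\bigr)+\bigl(\Gamma'_{L-ml}+[0,1]^k\bigr).\]
If $M_j\ne\emptyset$, the Brunn--Minkowski inequality and Lemma~\ref{lemma:hilbert} give $d_{j+L}\ge d_j+L/B'$. Whether or not $M_j$ is empty, it follows that
\[d_{j+L}^{k+1}-d_j^{k+1}\ge(k+1)\frac L{B'}\,d_j^k\qquad(j\le J-L).\]
For larger $j$ the left hand side is non-negative. Multiplying by $\theta^j/k!$ and summing we obtain
\[(\theta^{-L}-1)\sum_{j\ge0}\theta^jd_j|M_j|\ge(k+1)\frac L{B'}\sum_{j\le J-L}\theta^j|M_j|.\]
Among the subsets of $\mathbb R_{\ge0}^k$ of volume $|M_j|$, the simplex $\{|\gamma|\le d_j\}$ minimizes the integral of $|\gamma|$. Comparing it with $M_j+[0,1]^k$ we get $\sum_{\gamma\in M_j}(|\gamma|+k/2)\ge\frac k{k+1}d_j|M_j|$. Consequently
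\[\sum_{j\ge0}\theta^j\sum_{\gamma\in M_j}\Bigl(|\gamma|+\frac k2\Bigr)\ge\frac{kL}{B'(\theta^{-L}-1)}\sum_{j\le J-L}\theta^j|M_j|.\]
Now multiply by $(1-\theta)e^{-\langle\alpha,\kappa\rangle/q}/Q(v,\tau)$ and sum over all $(\kappa,\eta)$. The left hand side becomes $\sum p_i|\gamma_i|+k/2$. The sum on the right becomes at least $1-1/q$, by \eqref{eq:tail} and $Q(v,\tau)\ge1$. Since $\tau<\tau_1$, we arrive at
\[\frac1{kq}\sum_ip_i|\gamma_i|\ge\frac{L(1-1/q)}{B'q\,(e^{\tau_1L/q}-1)}-\frac1{2q}.\]
The right hand side tends to $1/(B'\tau_1)>1$ as $q\to\infty$. This proves \eqref{eq:moment}.

Define $v_\varepsilon$ by keeping the weights $\alpha$ and giving weight $\varepsilon>0$ to each $u_i\circ\mu$. Its centre is $\{z\}$, and $A(v_\varepsilon)=A(v)+k\varepsilon$. For small $\varepsilon$ we have $v_\varepsilon(s_i)=v(s_i)+\varepsilon|\gamma_i|$ for all $i$. By \eqref{eq:basis} and \eqref{eq:moment},
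\[\Phi(v_\varepsilon,\tau)\le\Phi_0+k\varepsilon+\log\sum_ip_ie^{-\varepsilon|\gamma_i|/q}<\Phi_0\]
when $\varepsilon$ is small enough. Thus the set
\[\Omega:=\{z\in V:\Phi(w,\tau)<\Phi_0\text{ for some }w\in\Val_z\}\]
contains a dense open subset of $Z$. On the other hand, by continuity and monotonicity of $\Phi$, the set $\Omega$ is a union of sets $X(\lambda,c)$ with rational $\lambda$ and $c$. These are countably many closed sets (Lemma~\ref{lemma:closed}), so one of them contains the irreducible variety $Z$. Hence $x\in\Omega$, contrary to the definition of $\Phi_0$.
\end{proof}

\begin{lemma}\label{lemma:variation}
Let $(s_i)$ be a basis of $R_{\le J}$ adapted to the degree and to $v$. Then $\sum p_i\deg s_i\le qt$. Moreover $\sum p_iw(s_i)\le qA(w)$ for all $w\in\Val_x$, with equality for $w=v$.
\end{lemma}

\begin{proof}
The first inequality says that $\partial\Phi/\partial\tau\ge0$ at the minimizer. Let $w\in\Val_x$ and $\varepsilon>0$. By Lemma~\ref{lemma:convex} some $v'\in\Val_x$ satisfies $A(v')\le A(v)+\varepsilon A(w)$ and $v'(s_i)\ge v(s_i)+\varepsilon w(s_i)$ for all $i$. By \eqref{eq:basis},
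\[0\le\Phi(v',\tau)-\Phi_0\le\varepsilon A(w)+\log\sum_ip_ie^{-\varepsilon w(s_i)/q}.\]
Divide by $\varepsilon$ and let $\varepsilon\to0$. For $w=v$ the opposite inequality follows in the same way from $v':=(1-\varepsilon)v$.
\end{proof}

\begin{theorem}\label{thm:interpolation}
If $B\le N$ is admissible, then
\[\iota(G,V)+1\le B\Bigl(1+\log\frac NB\Bigr).\]
\end{theorem}

\begin{proof}
Keep the above notation, with $q$ large. The ideal $\mathfrak n$ of the orbit $Gx$ is generated in degree at most $N$, and $v(\mathfrak n)>0$ by Proposition~\ref{prop:point}. Choose a rational $\varepsilon>0$ with $r+\varepsilon N<\lfloor\rho\rfloor+1$. By the equality in Lemma~\ref{lemma:variation} there are rational numbers $0<b_i<p_i/q$ such that
\[\sum_ib_iv(s_i)+\varepsilon v(\mathfrak n)>A(v).\]
Let $D$ be a common denominator of $\varepsilon$ and the $b_i$, and put
\[f:=\prod_is_i^{Db_i},\qquad\mathfrak b:=f\,\mathfrak n^{D\varepsilon},\qquad W:=\{z\in V:\lct_z(\mathfrak b)\le1/D\}.\]
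The set $W$ is $G$-stable, and the valuation $v$ shows that $x\in W$. By Lemma~\ref{lemma:variation} and $b_i<p_i/q$ we have $\lct_x(f)>1/D$, and by (V3) the same holds near $x$. Outside $Gx$ the ideals $\mathfrak b$ and $\langle f\rangle$ agree. Hence every point of $Gx$ is an isolated point of $W$.

Finally, $\mathfrak b$ is generated in degree at most $D(t+\varepsilon N)$, and $t+\varepsilon N<\lfloor\rho\rfloor+m$. By (V5) every function on $Gx$ is the restriction of a polynomial of degree at most $\lfloor\rho\rfloor-1$.
\end{proof}

\begin{corollary}\label{cor:interpolation}
Let $G$ be a finite group and $V$ a $G$-module. Let $n\ge2$ be an upper bound for the orders of the eigenvalues of the elements of $G$ on $V$. Then
\[\iota(G,V)+1\le\min\Bigl\{\exp(G)\Bigl(1+\log\frac{|G|}{\exp(G)}\Bigr),\ n^2\log^2(3|G|)\Bigr\}.\]
\end{corollary}

\begin{proof}
The expression $B(1+\log(N/B))$ increases in both variables for $1\le B\le N$, so we may assume that $V$ is non-zero and faithful. The first bound follows from Lemma~\ref{lemma:exp} and Theorem~\ref{thm:interpolation}. For the second put $B:=n^2\log(3N)$. If $B\le N$, use Proposition~\ref{prop:order} and $1+\log(N/B)\le\log(3N)$. Otherwise $\iota(G,V)+1\le N<B$.
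\end{proof}

\begin{remark}
A faithful $G$-module has a free orbit. So the polynomials of degree at most $\iota(G,V)$ contain the regular representation, and they span $\C(V)$ over $\C(V)^G$. For the degree needed here, Blum-Smith and Derksen \cite{bsd}, refining a result of Koll\'ar and Tiep, gave the general bound $|G|-1$, valid in any characteristic. In characteristic zero Corollary~\ref{cor:interpolation} replaces it by a bound logarithmic in $|G|$. For abelian groups this degree is the diameter of a directed Cayley graph, and the optimal bound is due to Klopsch and Lev \cite{klopsch-lev}.
\end{remark}

\section{A general bound on $\sigma(G)$ and $\bsep(G)$}\label{sec:main}

The wreath product $G\wr Z_2$ acts on $V\oplus V$, with $Z_2$ exchanging the summands.

\begin{lemma}\label{lemma:reduction}
For any $G$-module $V$ we have
\[\sigma(G,V)\le\iota(G,V)+1\qquad\text{and}\qquad\bsep(G,V)\le\iota(G\wr Z_2,V\oplus V).\]
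\end{lemma}

\begin{proof}
Let $x\ne0$. Choose a linear form $u$ without zeros on $Gx$, and a polynomial $f$ of degree at most $\iota(G,V)$ that agrees with $1/u$ on $Gx$. The average of $uf$ over $G$ takes the value $1$ at $x$ and vanishes at the origin. So one of its homogeneous components of positive degree is non-zero at $x$.

Let $Gx\ne Gy$ and $d:=\iota(G\wr Z_2,V\oplus V)$. The orbit of $(x,y)$ is the disjoint union of $Gx\times Gy$ and $Gy\times Gx$. Some polynomial of degree at most $d$ equals $1$ on the first part and $0$ on the second. Its average $F$ over $G\times G$ lies in $\C[V]^G_{\le d}\otimes\C[V]^G_{\le d}$ and satisfies $F(x,y)\ne F(y,x)$. Hence some element of $\C[V]^G_{\le d}$ separates $x$ from $y$.
\end{proof}

\begin{theorem}\label{thm:main}
Every finite group $G$ satisfies
\begin{align*}
\sigma(G)&\le\min\Bigl\{\exp(G)\Bigl(1+\log\frac{|G|}{\exp(G)}\Bigr),\ o(G)^2\log^2(3|G|)\Bigr\},\\
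\bsep(G)&\le\min\Bigl\{2\exp(G)\Bigl(1+\log\frac{|G|^2}{\exp(G)}\Bigr),\ 16\,o(G)^2\log^2(3|G|)\Bigr\}.
\end{align*}
\end{theorem}

\begin{proof}
We may assume that $G$ is non-trivial. The group $G\wr Z_2$ has order $2|G|^2$ and exponent $2\exp(G)$. The square of any of its elements lies in $G\times G$, so the eigenvalues on $V\oplus V$ have order at most $2o(G)$. Combine Lemma~\ref{lemma:reduction} with Corollary~\ref{cor:interpolation}, using $\log(6|G|^2)\le2\log(3|G|)$.
\end{proof}

Both parameters are needed in a bound on $\bsep(G)$:

\begin{proposition}\label{prop:lower}
We have $\sigma(G)\ge o(G)$ and $\bsep(G)\ge(\log|G|)^{1/4}$.
\end{proposition}

\begin{proof}
Neither $\sigma$ nor $\bsep$ increases on passing to a subgroup, by \cite[Section 5]{cd} and \cite[Theorem B]{kohls-kraft}. The first inequality follows from $\sigma(Z_n)=n$. Put $b:=\bsep(G)$, so that $b\ge o(G)$.

Let $Z_p^k$ act on $\C^{k+1}$ as the group of diagonal matrices of determinant $1$ whose diagonal entries are $p$th roots of unity. In an invariant monomial all exponents are congruent modulo $p$. The points $(1,1,\dots,1)$ and $(e^{2\pi i/p},1,\dots,1)$ lie in different orbits, and an invariant monomial separating them involves every variable. So $\bsep(Z_p^k)>k$. Consequently an abelian $p$-subgroup of $G$ has rank and exponent at most $b$, hence order at most $b^b$.

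A Sylow subgroup of order $p^a$ has an abelian subgroup of order $p^u$ with $a\le u(u+1)/2\le u^2$ \cite[Satz III.7.3]{huppert}. Thus $\log p^a\le(b\log b)^2/\log2\le b^3$. At most $b$ primes divide $|G|$, whence $\log|G|\le b^4$.
\end{proof}

\begin{ex}
(i) For a fixed non-trivial group $H$, the number $\bsep(H^k)$ lies between two positive constant multiples of $k$. So the factor $\log|G|$ in the bound $\bsep(G)=O(\exp(G)\log|G|)$ is of the right order. The reduction along normal subgroups in \cite{kohls-kraft} gives only the upper bound $\bsep(H)^k$.

(ii) For $G=GL_k(\mathbb F_q)$ we have $o(G)=q^k-1$ and $3|G|\le q^{k^2+2}$, so
\[q^k-1\le\sigma(G)\le\bsep(G)\le16(k^2+2)^2q^{2k}\log^2q,\]
whereas $|G|$ is of order $q^{k^2}$.
\end{ex}

\begin{remark}
By \cite[Section 4]{cd}, the generalized Noether number $\beta_k(G)$ is eventually a linear function of $k$ with slope $\sigma(G)$. This slope is now located between $o(G)$ and $o(G)^2\log^2(3|G|)$. We do not know whether the square of $o(G)$ can be replaced by its first power.
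\end{remark}

\section{$\beta(G)$ for $p$-groups}\label{sec:pgroups}

For $p$-groups we can treat generating invariants too. The argument combines the product identity behind Fogarty's proof of Noether's bound \cite{fogarty} with the nilpotency of the augmentation ideal modulo $p$, which Olson \cite{olson} used for the Davenport constant.

\begin{theorem}\label{thm:pgroups}
Let $|G|=p^a>1$, and let $\ell$ be the largest integer such that the $\ell$th power of the augmentation ideal of $\mathbb F_pG$ is non-zero. Then
\[\beta(G)\le a\ell+1\le a^3\exp(G).\]
\end{theorem}

\begin{proof}
Every $G$-module is a direct summand of a multiple $V$ of the regular one, so it suffices to bound $\beta(G,V)$. This number does not depend on the base field of characteristic zero. We work over $K:=\mathbb Q_p(\varpi)$, where $\varpi^\ell=p$, with ring of integers $\mathcal O$.

The augmentation ideal $I$ of $\mathbb ZG$ satisfies $I^{\ell+1}\subseteq I\cap p\mathbb ZG=pI$. Take a $G$-stable $\mathcal O$-lattice $\Lambda_0$ in $V^*$. The lattice
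\[\Lambda:=\sum_{i=0}^\ell\varpi^{-i}I^i\Lambda_0\]
then satisfies $I\Lambda\subseteq\varpi\Lambda$. Put $d:=a\ell+1$, and let $\mathfrak h$ be the ideal of $K[V]$ generated by the homogeneous invariants of positive degree. For $f_1,\dots,f_d\in\Lambda$, expanding the product shows that
\[f_1\cdots f_d\equiv\frac1{p^a}\sum_{g\in G}\prod_{i=1}^d(f_i-gf_i)\pmod{\mathfrak h}.\]
Let $\Lambda^d$ be the $\mathcal O$-span of all products of $d$ elements of $\Lambda$. The right hand side lies in $p^{-a}\varpi^d\Lambda^d=\varpi\Lambda^d$. By Nakayama's lemma the image of $\Lambda^d$ in $K[V]/\mathfrak h$ is zero, so $K[V]_d\subseteq\mathfrak h$. Every homogeneous invariant of degree greater than $d$ therefore lies in $K[V]^G_+K[V]_+$, and averaging over $G$ shows that it is decomposable.

By the theorems of Jennings and Lazard \cite[Chapter 11]{passman}, we have $\ell=(p-1)\sum_ii\log_p|D_i/D_{i+1}|$, where $D_i=\prod_{jp^h\ge i}\gamma_j(G)^{p^h}$ and $\gamma_j(G)$ is the lower central series. Since $D_i=1$ for $i>a\exp(G)/p$, we get $\ell<a^2\exp(G)$. This gives the second inequality.
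\end{proof}

\begin{remark}
In view of Proposition~\ref{prop:lower}, the Noether number of a $p$-group is also polynomially equivalent to $o(G)\log|G|$. For the Heisenberg group of odd order $p^3$ we have $\ell=4(p-1)$, hence $\beta(G)\le12p-11$. The bound of Cziszter \cite{cziszter} for this group is quadratic in $p$.
\end{remark}

Theorems~\ref{thm:main} and \ref{thm:pgroups} suggest that commutativity is irrelevant to the upper bound in \eqref{eq:ebk} even for generating invariants:

\begin{conjecture}\label{conj}
In characteristic zero every finite group satisfies
\[\beta(G)\le\exp(G)\Bigl(1+\log\frac{|G|}{\exp(G)}\Bigr).\]
\end{conjecture}

\end{document}
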